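\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Collapsed limits of Ricci-flat manifolds without manifold points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We first glue a thin Schwarzschild string into a static Ricci-flat metric along an embedded weighted geodesic crossing the domain. Then we use such strings as mirrors to lead further strings into any given open set. Finally we collapse the resulting spaces by screw motions. In every dimension $n\geq18$, this gives a sequence of relatively compact balls in Ricci-flat manifolds whose Gromov-Hausdorff limit is nowhere a topological manifold.
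\end{abstract}
\maketitle

\section{Introduction}
In \cite{CC}, Cheeger and Colding prove that a non-collapsed limit of manifolds with Ricci curvature bounded below is a topological manifold on an open dense set. If the manifolds are Einstein, then the limit metric is smooth on such a set. The question whether a manifold structure survives collapse is recorded as \cite[Open Problem 3.4]{Naber}. Under a lower Ricci bound alone the answer is negative, by examples of Hupp, Naber and Wang \cite{HNW} and of Zhou \cite{Zhou1,Zhou2}. Two-dimensional limits are treated by Bru\`e and Deng \cite{BD}.

The manifolds of \cite{HNW,Zhou1} are warped products with shrinking round spheres, so their Ricci curvature is unbounded from above. They leave the question open for Einstein metrics. In this article, we will show that the local form of the question has a negative answer even for Ricci-flat metrics.

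\begin{theorem}\label{main}
Let $n\geq18$ and $\eta>0$. There are smooth Ricci-flat $n$-manifolds $(M_j,g_j,p_j)$, in which $B_5(p_j)$ has compact closure, whose closed unit balls around $p_j$ converge to a compact metric space $X$ with the following properties:
\begin{itemize}
\item The Gromov-Hausdorff distance from $X$ to the unit ball of $\R^{n-2}$ is less than $\eta$;
\item For every non-empty open set $U\subset X$, the image of $H_{n-4}(U;\Z)$ in $H_{n-4}(X;\Z)$ has infinite rank.
\end{itemize}
In particular, no non-empty open subset of $X$ is a topological manifold.
\end{theorem}

This should be compared with the known regularity theorems for collapsed Einstein manifolds. In dimension four, Cheeger and Tian \cite{CT} bound the curvature away from finitely many points, given an $L^2$ curvature bound, and Sun and Zhang \cite{SZ} describe the hyperk\"ahler limits; see \cite{Ozuch} for recent examples. In any dimension, Naber and Zhang \cite{NZ} bound the curvature of a relatively compact Einstein ball which is close to a ball of $\R^k$, provided that the local fundamental group has rank $n-k$. By Theorem \ref{main}, without this last hypothesis the limit need not have a single manifold point.

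Our starting point is Min's analysis \cite{Min} of the metrics of Apostolov and Cifarelli \cite{AC}. He compares these metrics, outside a thin region, with the quotient of a product $V\times\R$ by a screw motion. He then shows that this quotient collapses along a torus of rotations of $V$ as well as along $\R$; this mechanism goes back to \cite{CG}. In \cite{Min} the space $V$ is flat. Here $V$ will be a static Ricci-flat space with many horizons, that is, components of the zero set of its Killing field. The horizons require different periods for the Killing field, so $V$ is not a manifold. However, with a different screw motion at each horizon, the quotients fit together into a smooth manifold which collapses to the orbit space. Each horizon leaves a hole in the limit.

It remains to make the horizons dense. They are created by the following gluing theorem, stated precisely as Theorem \ref{gluing}.

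\begin{theorem}\label{main2}
Let $h+N^2d\theta^2$ be a static Ricci-flat metric of dimension $q+2\geq17$ on a domain as in Definition \ref{config}. Let $\Gamma$ be an embedded geodesic of $N^{2q-2}h$ which leaves the domain transversally at both ends. Then on a slightly smaller domain there are static Ricci-flat metrics with one more horizon, a thin tube around $\Gamma$, which converge to the given metric away from $\Gamma$.
\end{theorem}

Surgery with the Schwarzschild metric was used by Anderson \cite{Anderson} to construct almost Ricci-flat metrics. Thin black strings along weighted geodesics are studied perturbatively in physics \cite{EHNO}, and related gluing problems appear in \cite{Hintz,MP}. The difficulty in Theorem \ref{main2} is that the string carries the negative mode of Gregory and Laflamme \cite{GL}, as well as zero modes. We control both by propagating estimates along the string from its ends.

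The proof of Theorem \ref{main} has three steps. In the first step, which occupies Sections \ref{s2}--\ref{s6}, we prove the gluing theorem. In the second step, in Section \ref{s7}, we use the fact that a thin string reflects geodesics, as in the degenerate billiards of \cite{Bolotin}. Finitely many strings suffice to send a geodesic from the boundary through any given open set, even one very close to an earlier horizon. In the last step, in Section \ref{s8}, we iterate and take the limit.

We end with what is not proved here. The manifolds $M_j$ are not complete, and we do not know whether closed or complete Einstein manifolds can have such a limit. The bound $n\geq18$ comes from crude estimates and is probably not sharp. It would also be interesting to decide the K\"ahler-Einstein case.

\section{The static Ricci-flat metrics}\label{s2}
We fix $q=n-3\geq15$. The letter $C$ denotes positive constants which may change from line to line.

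\begin{definition}\label{config}
A \emph{configuration} consists of a radius $R>9$, a smooth closed domain $Q$ in a neighborhood of the ball $\{|x|\leq R\}\subset\R^{q+1}$, and a Ricci-flat metric $g=h+N^2d\theta^2$ on $\mathring Q\times\R$, with $h,N$ independent of $\theta$, such that:
\begin{itemize}
\item $\partial Q$ is transverse to $\{|x|=R\}$, the set $Q\cap\{|x|=R\}$ is connected, and $Q\cap\{|x|<R\}$ is connected and simply connected;
\item $\partial Q$ has finitely many components $H_i$, called \emph{horizons}. For each of them there is a rational number $\beta_i>0$ such that $g$ extends to a smooth metric in the coordinates $(\sqrt{x_0}\,e^{2\pi\sqrt{-1}\theta/\beta_i},x')$, whenever $(x_0\geq0,x')$ are boundary coordinates of $Q$ at a point of $H_i$.
\end{itemize}
\end{definition}

The flat ball, with $N=1$ and no horizon, is a configuration. Replacing $R$ by a nearby radius gives again a configuration, and all radii below are close to $R$.

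If all $\beta_i$ lie in $\beta\Z$, then taking $\theta$ modulo $\beta$ gives an orbifold with orbit space $Q$. We denote by $\Omega_s$ its subset $\{|x|<s\}$. All tensors are assumed invariant under translations of $\theta$ and under $\theta\mapsto-\theta$, and regularity at $H_i$ refers to the above charts. We integrate against $N\,d\mathrm{vol}_h$, so that $\beta$ plays no role.

We will also need a twisted product. Choose a smooth function $a$ on $Q$ equal to $1/\beta_i$ near $H_i$, and put
\begin{align}\label{twist}
g^\tau=g+(dt+\tau a\,d\theta)^2.
\end{align}
Near $H_i$ this is $g+dt_i^2$, where $t_i=t+\tau\theta/\beta_i$. For $g^\tau$, tensors are assumed invariant under translations of $(\theta,t)$ and under $(\theta,t)\mapsto(-\theta,-t)$. We identify them for different $\tau$ by means of the horizontal and vertical splitting. The curvature form $\tau\,da\wedge d\theta$ is smooth, so the operators below depend smoothly on $\tau$, and $\Ric(g^\tau)=O(\tau)$ with all derivatives.

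For any metric, let $\delta=-\operatorname{div}$, $\delta^*Z=\frac12\mathcal L_Zg$, and
\begin{align*}
Bk&=\delta k+\tfrac12d\tr k,& B^*Z&=\delta^*Z-\tfrac12(\tr\delta^*Z)g,\\
D&=\Delta_L-2\delta^*B,& D^*&=\Delta_L-2B^*\delta .
\end{align*}
Here $\Delta_L$ is the Lichnerowicz Laplacian, and $\frac12D$ is the linearization of $\Ric$. We have the standard identities
\begin{align}\label{identities}
2B\delta^*=2\delta B^*=\nabla^*\nabla-\Ric,\qquad BD=\mathcal E,\quad D\delta^*=\mathcal E,\quad D^*B^*=\mathcal E,
\end{align}
where $\mathcal E$ stands for any operator of the form $u\mapsto\Ric*\nabla u+\nabla\Ric*u$.

The next lemma uses the continuation argument of \cite{Nomizu,AH}.

\begin{lemma}\label{continuation}
Consider $g$ or $g^0$ on $\Omega=\Omega_R\subset\Omega'=\Omega_{R'}$, with $R<R'$. Let $K\subset\mathring Q\cap\{|x|<R\}$ be a finite union of compact smooth arcs, possibly empty. Let $\phi$ be a distributional symmetric $2$-tensor on $\Omega'$, supported in $\bar\Omega$, with $D^*\phi=0$ off $K$.
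\begin{enumerate}
\item There is $\psi$ with $\Delta_L\psi=D^*\phi$ on $\Omega'$, such that $\psi=B^*Z_2$ off $K$ for a smooth invariant vector field $Z_2$.
\item If $K=\emptyset$, $\phi\in L^2$ and $\delta\phi=0$ in $\Omega$, then $\phi=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Solve $\delta B^*Z_1=\delta\phi$ on $\Omega'$ with zero boundary values, and let $\psi=\phi-B^*Z_1$. Then $\delta\psi=0$ and $\Delta_L\psi=D^*\phi$. Ricci-flat metrics are analytic in harmonic coordinates, so $\psi$ is analytic off $K$.

The equation $B^*Z=\psi$ prescribes $\delta^*Z$. By the identity
\begin{align}\label{prolong}
\nabla^2Z=\mathrm{Rm}*Z+\nabla(\delta^*Z)*g,
\end{align}
it implies a linear ODE for $(Z,\nabla Z)$ along curves, with analytic coefficients. So a local solution continues analytically along every path off $K$, and it stays invariant. Now $-Z_1$ is a solution on the connected shell $\Omega'\setminus\bar\Omega$. The orbit space of $\Omega'\setminus K$ is simply connected, since $K$ has codimension $q\geq3$. Hence $-Z_1$ extends to a solution $Z_2$, which proves (1).

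In case (2), $Z=Z_1+Z_2$ lies in $H^1_0(\Omega)$ and $\phi=B^*Z$. So $0=\la\phi,\delta^*Z\ra=\frac12\|\nabla Z\|^2$, and $\phi=0$.
\end{proof}

\section{The Schwarzschild metric}\label{s3}
On $S=\R^2\times\mathbb S^{q-1}$ consider the complete Ricci-flat metric
\begin{align*}
g_S=f\,d\vartheta^2+f^{-1}d\rho^2+\rho^2g_{\mathbb S^{q-1}},\qquad f=1-\rho^{2-q},\quad\rho\geq1,
\end{align*}
where $\vartheta$ has period $4\pi/(q-2)$. We write $\omega\in\mathbb S^{q-1}\subset\R^q$ for the angular variable. A bound $O(\rho^\nu)$ includes the bounds $O(\rho^{\nu-j})$ for derivatives of order $j$. There is a harmonic map $Y=(\rho+O(\rho^{3-q}))\,\omega$ from $S$ to $\R^q$, with radial coefficient.

Let $L$ be the Lichnerowicz Laplacian of $ds^2+g_S$, acting on invariant symmetric $2$-tensors independent of $s$. The following result is essentially in \cite{IK}. We include a proof in the form that we need.

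\begin{proposition}\label{kernel}
If $Lk=0$ and $k=O(\rho^{-\nu})$ for some $\nu>0$, then $k=\nabla^2\la v,Y\ra$ for some $v\in\R^q$. These tensors lie in the kernel of $L$, are $O(\rho^{1-q})$, and are odd under $\omega\mapsto-\omega$.
\end{proposition}
\begin{proof}
The last sentence is clear. Comparison with the flat Laplacian gives $k=O(\rho^{2-q})$. Decaying harmonic functions and $1$-forms on $S$ vanish by the maximum principle. So $k$ has no component involving $ds$, and $\tr k=0$, $\delta k=0$. Hence $k$ solves the linearized Einstein equation. If $k=\delta^*Z$, then $Z$ is harmonic, and it vanishes if it decays. Put $m=q-1$ and decompose $k$ into spherical harmonics.

For $k=\rho^2u(\rho)T$, with $T$ transverse traceless and $\nabla^*\nabla T=\mu T$ on the sphere, the equation is $\Delta u=(\mu+2)\rho^{-2}u$. So $u=0$.

For the modes built from a coclosed $1$-form $V$ on the sphere, we remove the term in $d\rho\cdot V$ by subtracting $\delta^*Z$ with $Z$ decaying. What remains is $\rho^2u(\rho)\delta^*V$. If $\delta^*V\neq0$, the Codazzi equation gives $u'=0$, so $u=0$.

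Now consider the modes built from a function $\mathcal Y$ with eigenvalue $\lambda=l(l+m-1)$. We will bring them, by subtracting some $\delta^*Z$, to the form
\begin{align*}
2\mathcal Y\,(a f\,d\vartheta^2+b f^{-1}d\rho^2+c\rho^2g_{\mathbb S^m}),
\end{align*}
where $a,b,c$ are smooth functions of $\rho\geq1$ and $a(1)=b(1)$. Let a dot denote $\rho\partial_\rho$, and let $x=\dot f/2f$. The Gauss equation of the level sets of $\rho$, and for $l\geq1$ their Codazzi equation, read
\begin{align}
mf(\dot a+(x+m-1)\dot c)&=m(m-1)(b-c)+\lambda(a+(m-1)c),\label{gauss}\\
\dot a+(m-1)\dot c&=(1-x)a+(x+m-1)b.\label{codazzi}
\end{align}

If $l\geq2$, the above form is reached with $Z=O(\rho^{3-q})$. The trace-free spherical part of the equation gives $a+b+(m-2)c=0$. Put $u=c-b$. Then \eqref{codazzi} becomes $mxc=\dot u+(2x+m-2)u$. Substituting into \eqref{gauss}, we find that the bounded function $F=\rho^{m-1}u$ satisfies
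\begin{align*}
(f^2\rho^{m-1}\dot F)^{\textstyle\cdot}=\lambda f\rho^{m-1}F.
\end{align*}
A non-zero solution which is regular at $\rho=1$ is monotone and unbounded. So $u=0$, and then $a=b=c=0$.

If $l\leq1$, we use the radial part of $Z$ to get $a=0$, and for $l=1$ its angular part to remove the mixed term. The $\vartheta\vartheta$ equation then gives $\dot b=m\dot c$. For $l=0$ the functions $b,c$ are bounded, and \eqref{gauss} gives $(1+f)(b-c)^{\textstyle\cdot}=2(m-1)(b-c)$. So $b=c$ is constant, and it equals $a(1)=0$. Thus $k=\delta^*Z$ with $Z$ radial, and the spherical components of $k$ show that $Z$ decays.

For $l=1$, \eqref{codazzi} shows that $b$ is a multiple of $f^{m/(2m-2)}\rho^m$, which is not smooth at $\rho=1$. So $b=0$ and $c$ is constant, and the spherical gradient of $\mathcal Y$ removes $c$. Thus $k=\delta^*Z$. The radial and spherical components of $k$ show that $Z-\nabla\la v,Y\ra$ decays for some $v$. This difference is harmonic, so it vanishes.
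\end{proof}

\begin{proposition}\label{fredholm}
\begin{enumerate}
\item Let $0<\nu<q-2$. If $F=O(\rho^{-\nu-2})$ is orthogonal to the tensors $\nabla^2\la v,Y\ra$, then $Lk=F$ has a solution $k=O(\rho^{-\nu})$, depending linearly and continuously on $F$.
\item The non-positive spectral subspace of $L$ has a finite orthonormal basis $e_a=O(\rho^{1-q})$, with $Le_a=-\lambda_ae_a$. If $u$ is orthogonal to all $e_a$, then $\|\nabla u\|^2+\|u/\rho\|^2\leq C\la Lu,u\ra$.
\end{enumerate}
\end{proposition}
\begin{proof}
On invariant tensors, $L$ is asymptotic to the Laplacian of $\R^q$. So (1) follows from Proposition \ref{kernel} and the Fredholm theory in weighted spaces \cite{Bartnik}.

For (2), we have $L=\nabla^*\nabla+O(\rho^{-q})$ and the Hardy inequality $\|u/\rho\|\leq C\|\nabla u\|$. So the quadratic form of $L$ is a compact perturbation of $\|\nabla u\|^2$. Hence there are finitely many negative eigenvalues, and their eigentensors decay exponentially. The form is non-negative on the orthogonal complement of the $e_a$. If it were not coercive there, compactness would give $u\neq0$ in this complement with $u/\rho\in L^2$ and $Lu=0$. This contradicts Proposition \ref{kernel}.
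\end{proof}

\section{The approximate solution}\label{s4}
From now on, a \emph{geodesic} of a configuration is a geodesic of
\begin{align*}
\hat h=N^{2q-2}h
\end{align*}
in $\mathring Q$. Let $\Gamma$ be an embedded geodesic arc which crosses $\{|x|=R\}$ exactly twice, transversally, and has its ends outside the ball.

For any curve $\gamma$ near $\Gamma$, let $(s,y)\in I\times\R^q$ be Fermi coordinates along $\gamma$ for the metric $N^{-2}h$, with a parallel normal frame. Let $\kappa(s)$ be the curvature vector of $\gamma$ in this metric, and write $\log N=w(s)+\la A(s),y\ra+O(|y|^2)$. Then
\begin{align*}
g=g_*+O(|y|^2),\qquad g_*=e^{2w+2\la A,y\ra}(e^{-2\la\kappa,y\ra}ds^2+dy^2+d\theta^2).
\end{align*}
The curve $\gamma$ is a geodesic if and only if $\kappa=qA$.

Put $y=\e\rho\omega$, $\theta=\e\vartheta$ and $r=\e\rho$, and fix a small $r_0$. On the subset $\{r\leq r_0\}$ of $I\times S$ define
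\begin{align}\label{ansatz}
g_{\gamma,\e}=e^{2w+2\e\la A,Y\ra}(e^{-2\e\la\kappa,Y\ra}ds^2+\e^2g_S)+\chi(\rho)(g-g_*),
\end{align}
where $\chi=0$ for $\rho\leq2$ and $\chi=1$ for $\rho\geq3$.

We identify tensors for $ds^2+\e^2g_S$ isometrically with tensors for $ds^2+g_S$, by scaling the second factor. We write $T\in\mathcal S^\nu$ if $T$ is smooth down to $\e=0$ and $|\partial_s^a\partial_\e^b\nabla_S^cT|\leq C\rho^{\nu+b-c}$ for all $a,b,c$. If moreover $T$ vanishes to order $j$ at $\e=0$, then $T\in\e^j\mathcal S^{\nu+j}$ by Taylor's formula.

For $\rho\geq3$ we have $g_{\gamma,\e}-g\in\mathcal S^{2-q}$. Since $g$ is Ricci-flat, it follows that $\e^2\Ric(g_{\gamma,\e})\in\mathcal S^{-q}$. Since $Y$ is harmonic, the formulas for a warped product and a conformal change give
\begin{align}\label{firstorder}
\e^2\Ric(g_{\gamma,\e})=\e\nabla_S^2\la\kappa-qA,Y\ra+O(\e^2).
\end{align}

Fix an integer $\ell\geq2q+20$, and let $\|T\|_\ell=\sum_{j\leq\ell}\e^j\|\nabla^jT\|_{L^2}$.

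\begin{proposition}\label{approx}
There are curves $\gamma_\e$, depending smoothly on $\e$ with $\gamma_0=\Gamma$, and invariant metrics $g_\e$ over $Q_\e=Q\setminus\{|y|<\e\}$, such that:
\begin{itemize}
\item $g_\e=g_{\gamma_\e,\e}+e^{2w}\sum_{j=2}^6\e^jk_j$ for $r\leq r_0/2$, with $k_j\in\mathcal S^{j+2-q}$;
\item $g_\e-g=O(\e^{q-2})$ with all derivatives for $r\geq r_0/2$, and $g_\e=g$ for $r\geq r_0$;
\item $\|\Ric(g_\e)\|_\ell\leq C\e^{5+q/2}$ on a neighborhood of $\{|x|\leq R\}$.
\end{itemize}
\end{proposition}
\begin{proof}
Suppose that $\gamma_\e$ and $k_2,\dots,k_{j-1}$ have been chosen so that $\e^2\Ric=\e^jF_j+O(\e^{j+1})$. By \eqref{firstorder} this holds for $j=2$ with $\gamma_\e=\Gamma$. Each $\e^ik_i$ lies in $\mathcal S^{2-q}$, so $F_j=O(\rho^{j-q})$.

Move $\gamma_\e$ by $\e^{j-1}v(s)$, where $v$ is a normal field. Formula \eqref{firstorder} holds for every curve, also after adding the $k_i$, and its remainder depends smoothly on the curve. So the terms of order less than $j$ remain zero, and $F_j$ changes by $\nabla_S^2\la\mathcal Jv,Y\ra$. Here $\mathcal J$ is the linearization of $\kappa-qA$, which is $\partial_s^2$ plus lower order terms. On an interval $\mathcal J$ is surjective. So we may assume that $F_j(s,\cdot)$ is orthogonal to the kernel of $L$ for every $s$.

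Solve $Lk_j=-2F_j$ by Proposition \ref{fredholm}. Let $B_0$ be the Bianchi operator of $ds^2+g_S$ with the $s$-derivatives dropped. The leading term of the Bianchi identity is $B_0F_j=0$. So $B_0k_j$ is harmonic and decays, hence it is zero. Therefore adding $e^{2w}\e^jk_j$ cancels $F_j$.

After the step $j=6$ we have $\Ric\in\e^5\mathcal S^{7-q}$. The measure is comparable to $\e^q\rho^{q-1}d\rho\,d\omega\,ds$ and $q>14$, so the norm of this term is $O(\e^{5+q/2})$. Finally we cut off the difference with $g$ between $r_0/2$ and $r_0$. This adds an error $O(\e^{q-2})$, which is smaller.
\end{proof}

\section{The uniform linear estimate}\label{s5}
Fix $\Omega'=\Omega_{R'}$ with $R'$ slightly larger than $R$. A sequence of invariant metrics $\tilde g_i$ over $\{|x|\leq R'\}$ is called \emph{admissible} if it is of one of the following types:
\begin{itemize}
\item[(I)] $\tilde g_i=g+k_i$ or $\tilde g_i=g^{\tau_i}+k_i$, with $\tau_i\to0$ and $k_i\to0$ in $C^3$;
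\item[(II)] $\tilde g_i=g_\e+k_i$, with $\e=\e_i\to0$ and $\e^j|\nabla^jk_i|\leq\e^{7/2}$ for $j\leq3$.
\end{itemize}
In both cases $\Ric(\tilde g_i)\to0$ in $C^1$. The aim of this section is the following estimate.

\begin{proposition}\label{estimate}
Let $\tilde g_i$ be admissible, and let $\Omega=\Omega_{R_i}$ with $R_i\leq R$ close to $R$. There is $C$ such that, for all large $i$ and all $\phi\in C_c^\infty(\Omega)$,
\begin{align}\label{dual}
\|\phi\|_{L^2}\leq C\left(\|D^*\phi\|_{L^2}+\|\delta\phi\|_{H^{-1}(\Omega)}\right),
\end{align}
where $H^{-1}(\Omega)$ is the dual of $H^1_0(\Omega)$.
\end{proposition}

In case (II) we extend $r$ by $r_0$ outside the tube. The Hardy inequality of $S$ gives $\|Z/r\|\leq C\|Z\|_{H^1}$. So a sequence which is bounded in $H^1$ does not concentrate on $\Gamma$, and a subsequence converges in $L^2$. In particular the Poincar\'e inequality holds on $H^1_0(\Omega')$ with a uniform constant.

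\subsection{Propagation along the string}
\begin{lemma}\label{propagation}
In case (II), let $\psi_i$ be bounded in $L^2(\Omega')$, with $\Delta_L\psi_i\to0$ in $L^2$. Suppose that $\psi_i\to0$ in $L^2_{loc}(\Omega'\setminus\Gamma)$, and in $L^2$ near one point of $\Gamma\cap\Omega'$. Then $\psi_i\to0$ in $L^2_{loc}(\Omega')$.
\end{lemma}
\begin{proof}
We drop the index $i$. By elliptic estimates at scale $\e$, the tensors $\e\nabla\psi$ and $\e^2\nabla^2\psi$ are bounded in $L^2_{loc}$. So we may replace $\tilde g_i$ by $g_\e$. Let $I$ now be any relatively compact interval of $\Gamma\cap\Omega'$ containing the given point, and fix a small $r_1$. Since $\psi\to0$ in $H^1_{loc}$ off $\Gamma$, we may cut off $\psi$ so that it vanishes for $r\geq r_1/2$. On $I\times S$, with the metric $ds^2+\e^2g_S$, we then have
\begin{align}\label{tube}
(-\partial_s^2+\e^{-2}L+\mathcal R)\psi\to0\quad\text{in }L^2,\qquad\mathcal R=a_2\nabla^2+a_1\nabla+a_0.
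\end{align}
By \eqref{ansatz}, $|\partial_s^b\nabla^ca_j|\leq Cr^{j-1-c}$. We may assume that $a_j=0$ for $r\geq r_1$.

Rescale the tensors $e_a$ to have unit norm on $(S,\e^2g_S)$, and write $\psi=\sum\alpha_a(s)e_a+\psi^\perp$, with $\psi^\perp$ orthogonal to all $e_a$ for each $s$. Define
\begin{align*}
m(s)=|\alpha|+\e|\alpha'|,\qquad E(s)^2=\int_{\{s\}\times S}|\nabla\psi^\perp|^2+r^{-2}|\psi^\perp|^2.
\end{align*}
The function $m$ is bounded in $L^2$.

\emph{The orthogonal part.} Pair \eqref{tube} with $\chi(s)^2\psi^\perp$, where $\chi$ is a cutoff function. The operator $-\partial_s^2+\e^{-2}L$ preserves the decomposition, and it is coercive on $\psi^\perp$ by Proposition \ref{fredholm}. After one integration by parts, $\mathcal R\psi^\perp$ contributes at most $Cr_1\|\chi E\|^2$ and $\mathcal R(\alpha_ae_a)$ at most $C\|\chi m\|\|\chi E\|$, apart from terms containing $\chi'$. For small $r_1$ we get
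\begin{align*}
\|\chi E\|\leq C\|\chi m\|+C_\chi\|\psi^\perp\|_{L^2(\operatorname{supp}\chi)}+o(1),
\end{align*}
with $C$ independent of $\chi$. So $E$ is bounded in $L^2_{loc}$, and $\psi^\perp$ does not concentrate on $\Gamma$. Away from $\Gamma$, both $\psi$ and $\alpha_ae_a$ tend to zero. Hence $\psi^\perp\to0$ in $L^2$, locally in $s$, and
\begin{align}\label{Ebound}
\|\chi E\|\leq C\|\chi m\|+o(1).
\end{align}

\emph{The amplitudes.} Below, $o(1)$ denotes functions tending to zero in $L^2_{loc}(I)$. Let $\Lambda=\operatorname{diag}(\lambda_a)$. Projecting \eqref{tube} onto the $e_a$ and integrating by parts along $S$, we get
\begin{align}\label{ode}
\alpha''+\e^{-2}\Lambda\alpha=\e^{-1}p_0\alpha+p_1\alpha'+\e\big(p_2\alpha'+O(E)\big)'+O(E)+o(1).
\end{align}
The matrices $p_j(s)$ are bounded, together with their derivatives, uniformly in $\e$.

We claim that the block of $p_0$ from the kernel of $L$ to itself is $O(\e)$. By \eqref{ansatz}, the terms of size $\e^{-1}$ in $\la\mathcal Re_a,e_b\ra$ have two sources. The first is linear in $\la A,Y\ra$ and $\la\kappa,Y\ra$. It is odd under $\omega\mapsto-\omega$, so it vanishes when $e_a$ and $e_b$ are both odd. The second is $w'$ times a contraction of $ds\otimes\nabla_Se_a\otimes e_b$. It vanishes because the kernel elements have no component involving $ds$. This proves the claim.

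Let $\xi=\alpha'-\e(p_2\alpha'+O(E))$, where the bracket is the one in \eqref{ode}. Then $\alpha'=\xi+O(\e|\xi|+\e E)$. Split $\alpha=(\alpha_0,\alpha_-)$ and $\xi=(\xi_0,\xi_-)$ according to whether $\lambda_a=0$ or $\lambda_a>0$, and put $z=(\Lambda^{1/2}\alpha_-,\e\xi_-)$. With $W=|\alpha_0|+|\xi_0|+|z|+E$, equation \eqref{ode} becomes
\begin{align*}
z'&=\e^{-1}\Theta z+O(W)+o(1),\\
\alpha_0'&=\xi_0+O(|z|+\e|\xi_0|+\e E),\\
\xi_0'&=\e^{-1}p(s)z+O(W)+o(1).
\end{align*}
Here $\Theta$ is a constant invertible skew-symmetric matrix, and $p,p'$ are bounded. Therefore $\zeta=\xi_0-p\Theta^{-1}z$ satisfies $\zeta'=O(W)+o(1)$. For $U=(|\alpha_0|^2+|\zeta|^2+|z|^2)^{1/2}$ we obtain
\begin{align}\label{gronwall}
|U'|\leq C(U+E)+o(1),\qquad m\leq C(U+\e^2E).
\end{align}

By assumption and \eqref{Ebound}, there is an interval on which $\alpha_0,z,E$ tend to zero in $L^2$. There we have $\alpha_0'=\zeta+O(\e|\zeta|)+o(1)$ and $\zeta'=O(|\zeta|)+o(1)$. On a short subinterval, the second equation shows that $\zeta$ differs from its mean $\bar\zeta$ by at most $\frac12|\bar\zeta|$, up to a term tending to zero. Testing the first equation against a bump function then gives $\bar\zeta\to0$. So $U\to0$ on this subinterval.

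By \eqref{gronwall}, $U$ is now bounded in $H^1_{loc}(I)$, and a subsequence converges locally uniformly to a function $u$. By \eqref{Ebound} and \eqref{gronwall}, for all $s_1<s_2$,
\begin{align*}
|u(s_2)-u(s_1)|\leq C(s_2-s_1)\sup_{[s_1,s_2]}u.
\end{align*}
Since $u$ vanishes somewhere, it vanishes identically. So $\alpha\to0$, which proves the lemma.
\end{proof}

\subsection{A Korn inequality}
\begin{lemma}\label{korn}
Fix $R''\in(R,R')$. On the shell $\mathcal A=\{R_i<|x|<R''\}$ we have $\|Z\|_{H^1}\leq C(\|\delta^*Z\|+\|Z\|)$ for large $i$. Moreover, there are uniformly bounded extension operators $H^1(\mathcal A)\to H^1(\Omega_{R''})$.
\end{lemma}
\begin{proof}
Case (I) is classical. In case (II) put $[Z]=\|\nabla Z\|+\|Z/r\|$. Fix a large $T$, and a function $\chi(\rho)$ which is $0$ for $\rho\leq\sqrt T$ and $1$ for $\rho\geq T$, with $|d\chi|\leq C/(r\log T)$. We apply the Korn and Hardy inequalities of the fixed metric $g$ to $\chi Z$. For large $i$ this gives
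\begin{align}\label{outer}
[Z]_{\{\rho\geq T\}}\leq C(\|\delta^*Z\|+\|Z\|)+C(\log T)^{-1}[Z].
\end{align}

Cover $\mathcal A\cap\{\rho\leq2T\}$, with bounded overlap, by cells on which $\rho\leq2T$ and $|x|$ ranges over an interval of length $\e T$. After rescaling, the cells converge to a compact family of Lipschitz domains in $\R\times S$. The invariant Killing fields of $\R\times S$ are spanned by $\partial_s$ and the rotations of $\mathbb S^{q-1}$. They satisfy $[Z]_{cell}\leq C[Z]_{cell\cap\{\rho\geq T\}}$, with $C$ independent of $T$. So the Korn inequality modulo Killing fields gives, for all $Z$ and large $i$,
\begin{align*}
[Z]_{cell}\leq C[Z]_{cell\cap\{\rho\geq T\}}+C_T\|\delta^*Z\|_{cell}.
\end{align*}
We sum the squares, use \eqref{outer}, and take $T$ large. This proves the inequality.

The extension is given by reflection in the variable $|x|$ followed by a cutoff. Near $\Gamma$ we use $|x|$ and the point of $S$ as coordinates. The reflection is bounded for the norm $[Z]$, which is equivalent to the $H^1$ norm.
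\end{proof}

\subsection{Proof of Proposition \ref{estimate}}
Suppose that $\|\phi_i\|=1$, while the bracket in \eqref{dual} tends to zero. Pass to a subsequence so that $R_i$ converges and $\phi_i$ converges weakly, off $\Gamma$ in case (II). The limit $\phi$ lies in $L^2$. Since $\Gamma$ has codimension greater than $4$, tensors vanishing near it are dense in $H^2$. So the limiting equations $D^*\phi=0$ on $\Omega'$ and $\delta\phi=0$ on $\Omega$ hold across $\Gamma$. By Lemma \ref{continuation}, $\phi=0$.

Solve $\delta B^*Z_i=\delta\phi_i$ in $H^1_0(\Omega')$. The sequence $Z_i$ is bounded in $H^1$, and its weak limits are harmonic with zero boundary values. So $Z_i\to0$ in $L^2$. By \eqref{identities}, the tensor $\psi_i=\phi_i-B^*Z_i$ satisfies
\begin{align*}
\Delta_L\psi_i=D^*\phi_i+\mathcal EZ_i\to0\quad\text{in }L^2(\Omega').
\end{align*}
It converges weakly to zero, hence strongly on compact sets which, in case (II), avoid $\Gamma$. Outside $\Omega$ we have $(\nabla^*\nabla-\Ric)Z_i=0$. So the Caccioppoli inequality gives $\psi_i\to0$ in $L^2_{loc}(\{R<|x|<R'\})$. By Lemma \ref{propagation}, $\psi_i\to0$ in $L^2(\Omega_{R''})$.

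On $\mathcal A$ we have $B^*Z_i=-\psi_i$. By Lemma \ref{korn}, there are $Z_i'\to0$ in $H^1$ which agree with $Z_i$ on $\mathcal A$. Then $V_i=Z_i-Z_i'$ is bounded in $H^1_0(\Omega)$, and $\phi_i-B^*V_i\to0$ in $L^2$. Hence
\begin{align*}
o(1)=\la\delta\phi_i,V_i\ra=\la B^*V_i,\delta^*V_i\ra+o(1)=\tfrac12\|\nabla V_i\|^2+o(1).
\end{align*}
So $\phi_i\to0$ in $L^2$, which is a contradiction.\qed

\section{The exact solutions}\label{s6}
\subsection{Newton iteration}
\begin{proposition}\label{newton}
Let $R_1<R$. Let $\tilde g$ be either $g_\e$ with $\e$ small, or an invariant metric on $\bar\Omega_R$ close in $C^\infty$ to $g$ or to $g^\tau$ with $\tau$ small. In the second case put $\e=1$. Then there is a smooth invariant Ricci-flat metric $\tilde g+k$ on $\Omega_{R_1}$ with
\begin{align*}
\sum_{j\leq3}\e^j|\nabla^jk|\leq C\e^{-1-q/2}\|\Ric(\tilde g)\|_\ell.
\end{align*}
\end{proposition}
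\begin{proof}
First consider a late term of an admissible sequence, and $F\in L^2(\Omega)$. By \eqref{dual} and duality, there are $k_0\in L^2$ and $V\in H^1_0$, bounded and linear in $F$, with $Dk_0+2\delta^*V=F$. Solve $B\delta^*Z=Bk_0-V$ in $H^1_0$. Then $k=k_0-\delta^*Z$ satisfies $Bk=V$ and $\Delta_Lk=F+\mathcal EZ$, where $\|\mathcal EZ\|\leq\frac12\|F\|$. A Neumann series gives a linear operator $\mathcal G$ with
\begin{align}\label{green}
\Delta_L\mathcal GF=F,\qquad B\mathcal GF\in H^1_0(\Omega),\qquad\|\mathcal GF\|\leq C\|F\|.
\end{align}
Since this holds along every admissible sequence, it holds with one constant for all sufficiently small perturbations of the two types. A perturbation given only on $\bar\Omega$ can be extended to $\Omega'$ with comparable scaled $C^3$ norm.

After unwrapping $\theta$, our metrics have bounded geometry at scale $\e$. Balls of radius $\e$ have measure at least $\e^{q+2}/C$. So Sobolev embedding for the norms $\|\cdot\|_\ell$ loses a factor $\e^{-1-q/2}$.

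Let $e=\|\Ric\|_\ell$, $k=-2\mathcal G\Ric$ and $V=Bk$. On a smaller domain, interior estimates give $\|k\|_{\ell+2}\leq Ce$. By \eqref{identities} and $B\Ric=0$, we have $(\nabla^*\nabla-\Ric)V=\mathcal Ek$. Since $V\in H^1_0$, it follows that
\begin{align*}
\|V\|_{H^1}\leq C\|\Ric\|_{C^1}\|k\|_{L^2}\leq C\e^{-2-q/2}e^2.
\end{align*}
Interior estimates give the same bound for $\|V\|_{\ell+1}$. The Ricci tensor of the corrected metric is $-\delta^*V$ plus terms quadratic in $k$. So its norm is at most $C\e^{-3-q/2}e^2$.

We iterate, decreasing the radius by a small multiple of $2^{-i}\e$ at step $i$. The constants of the interior estimates grow at most geometrically, so
\begin{align*}
e_{i+1}\leq C^{i+1}\e^{-3-q/2}e_i^2.
\end{align*}
By assumption or by Proposition \ref{approx}, $\e^{-3-q/2}e_0$ is small. Hence the $e_i$ decay doubly exponentially, and the sum of the corrections satisfies the stated bound. For $g_\e$ this bound is $O(\e^4)$, so all the iterates stay in the range where \eqref{green} holds. The same estimates in higher norms are linear in the highest derivatives. So the iteration converges in $C^\infty$.
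\end{proof}

\begin{theorem}\label{gluing}
Let $\Gamma$ be as in Section \ref{s4} and $R_1<R$. For small $\e$ there is a Ricci-flat metric $g_\e'=h'+N'^2d\theta^2$ over $Q_\e\cap\{|x|<R_1\}$ with $\e^j|\nabla^j(g_\e'-g_\e)|\leq C\e^4$ for $j\leq3$. If $R_1$ is close to $R$ and $4\pi\e/(q-2)$ is rational, then it defines a configuration of any radius slightly less than $R_1$.
\end{theorem}
\begin{proof}
We apply Proposition \ref{newton}. The new horizon has period $4\pi\e/(q-2)$. The topological conditions of Definition \ref{config} persist because $\Gamma$ has codimension at least $3$.
\end{proof}
We call this operation \emph{inserting a string along $\Gamma$}.

\subsection{Collapse by screw motions}
\begin{proposition}\label{screw}
For any configuration and $\eta>0$, there is a smooth Ricci-flat $n$-manifold with an isometric action of a $2$-torus whose orbits have diameter less than $\eta$, and whose orbit space is $Q\cap\{|x|<9\}$ with a metric between $(1-\eta)h$ and $(1+\eta)h$.
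\end{proposition}
\begin{proof}
For small $\tau>0$, Proposition \ref{newton} gives an invariant Ricci-flat metric $g^\tau+O(\tau)$. Choose a small $\beta>0$ with all $\beta_i\in\beta\Z$, and take $(\theta,t)$ modulo $\beta\Z\times\tau\Z$.

Let $V$ be a smooth chart at $H_i$, in which $\theta$ has period $\beta_i$. Over this chart, our space is the quotient of $V\times\R$ by the screw motion
\begin{align*}
(\theta,t_i)\mapsto(\theta+\beta,\ t_i+\tau\beta/\beta_i).
\end{align*}
Indeed, the power $\beta_i/\beta$ of this map is the translation of $t_i$ by $\tau$. The action is free and properly discontinuous, so the space is a smooth manifold. By \eqref{twist}, the orbits have diameter $O(\beta+\tau)$.
\end{proof}

\section{The geodesics of a configuration}\label{s7}
A unit vector for $\hat h$, at a point of $\mathring Q\cap\{|x|<R\}$, is called \emph{incoming} if its geodesic, followed backwards, reaches $\{|x|>R\}$. A vector $v$ and its geodesic are called \emph{free} if both $v$ and $-v$ are incoming. These are open conditions.

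\begin{lemma}\label{recurrence}
Almost every incoming vector is free. In particular, free vectors exist.
\end{lemma}
\begin{proof}
The geodesic flow preserves the Liouville measure, which is finite over the ball. The vectors in a compact set which reach $\{N=c\}$ within time $T$ have measure at most $CT$ times the $\hat h$-area of $\{N=c\}$. This area tends to zero with $c$. So almost no geodesic runs into a horizon.

Now consider the incoming vectors which stay in the ball for all positive time. Sort them by the integer part of the time since their last entry. This gives infinitely many disjoint sets of equal measure, which must be zero.
\end{proof}

\subsection{General position}
We cannot perturb a Ricci-flat metric locally. Instead we use a duality argument of the kind used for Runge approximation \cite{Malgrange}.

\begin{lemma}\label{general}
Consider two compact geodesic segments in $\{|x|<R\}$, possibly equal, issuing from a point $p$ and having only finitely many double points. Any double point other than the common start can be removed by an arbitrarily $C^3$-small Ricci-flat perturbation of $g$, defined on a slightly smaller domain containing the segments. The starting point is kept fixed, and the initial velocities may be prescribed smooth functions of the metric at $p$.
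\end{lemma}
\begin{proof}
Let the double point be $\gamma_1(t_1)=\gamma_2(t_2)$. We may assume that $t_2>0$, and that $t_1<t_2$ if $\gamma_1=\gamma_2$. The two tangents are independent; let $\nu\neq0$ be orthogonal to both. For a variation $k$ of $g$, let $\xi_1,\xi_2$ be the resulting variations of the two geodesics, and put
\begin{align*}
\mu(k)=\la\nu,\xi_2(t_2)-\xi_1(t_1)\ra.
\end{align*}
Suppose that $\mu(k)\neq0$ for some solution of $Dk=0$ on $\Omega=\Omega_R$. By Proposition \ref{newton}, there are Ricci-flat metrics $g+tk+O(t^2)$ on a slightly smaller domain. For small $t\neq0$ they separate the two branches.

So suppose that $\mu$ vanishes on all solutions. Define a distribution supported in $\bar\Omega$ by $\phi(F)=\mu(\mathcal GF)$. If $F=Dk$ with $k$ smooth on $\Omega'$, then $B\mathcal GF$ is harmonic and lies in $H^1_0$, so it vanishes. Hence $D(\mathcal GF-k)=0$, and $\phi(Dk)=\mu(k)$. This means that $D^*\phi=\mu$. By Lemma \ref{continuation}, there is $\psi$ with $\Delta_L\psi=\mu$ and $\psi=B^*Z_2$ off the segments.

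Let $J$ be the Jacobi field along $\gamma_2$ with $J(t_2)=0$ and $J'(t_2)=-\nu$. It is normal to $\gamma_2$. Choose a simple point of $\gamma_2$ just before $t_2$, where $J\neq0$. Let $\hat k$ be the variation of $\hat h$. By the linearized geodesic equation, near this point $\mu(k)$ equals $\frac12\int(\nabla_J\hat k)(\gamma_2',\gamma_2')$ plus an integral along $\gamma_2$ of order zero in $k$. Moreover
\begin{align*}
\hat k(\gamma_2',\gamma_2')=k(T,T)+(q-1)k(e_\theta,e_\theta),
\end{align*}
where $T$ and $e_\theta$ are the $g$-unit vectors along $\gamma_2'$ and $\partial_\theta$. Let $r$ be the distance to $\gamma_2$. The fundamental solution in codimension $q$ gives
\begin{align*}
\psi=c\,(\partial_Jr^{2-q})\big(T\otimes T+(q-1)e_\theta\otimes e_\theta\big)+o(r^{1-q}),\qquad|\nabla\psi|\leq Cr^{-q},
\end{align*}
with $c\neq0$. Since $\delta^*Z_2=\psi-\frac1q(\tr\psi)g$, we get
\begin{align*}
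Z_2(\log N)=(\delta^*Z_2)(e_\theta,e_\theta)=(q-2)c\,\partial_Jr^{2-q}+o(r^{1-q}).
\end{align*}
But integrating \eqref{prolong} radially gives $|Z_2|\leq Cr^{2-q}$. This is a contradiction.
\end{proof}

\subsection{Reflection by a string}
\begin{lemma}\label{reflection}
Let $w$ be the unit tangent of $\Gamma$ at $p$, let $\nu\perp w$ be a unit vector, and let $0<\varphi<\pi/2$. Put $v^\pm=\cos\varphi\,w\pm\sin\varphi\,\nu$. After inserting a string along $\Gamma$, there are geodesics which converge as $\e\to0$ to the broken geodesic arriving at $p$ with velocity $v^-$ and leaving with velocity $v^+$. The convergence is in $C^1$ away from $p$, as long as the limit does not meet $\Gamma$ again.
\end{lemma}
\begin{proof}
At scale $\e$ near $p$, the new metrics $\hat h'$ converge in $C^2_{loc}$ to a multiple of $f^{q-1}(ds^2+f^{-1}d\rho^2+\rho^2g_{\mathbb S^{q-1}})$. The half-plane $\{\omega=\nu\}$ is totally geodesic. Along its geodesics, $f^{(q-1)/2}$ times the cosine of the angle with $\partial_s$ is constant. So the geodesic tangent to $\partial_s$ where $f^{(q-1)/2}=\cos\varphi$ stays away from the horizon, and its asymptotic directions are $v^\pm$.

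Take the geodesic of $\hat h'$ with the same initial data. For large $T$ and small $\e$, it crosses $\{\rho=T\}$ with directions close to $v^\pm$. For $\rho\geq T$, the connections of $\hat h'$ and $\hat h$ differ by $O(\e^{-1}\rho^{1-q})+o(1)$. While $r$ is small, it increases at a definite rate along both halves of the geodesic. So the total additional deflection is $O(T^{2-q})+o(1)$. We let $\e\to0$ and then $T\to\infty$.
\end{proof}

\subsection{Reaching an open set}
We will keep a \emph{protected set} $P\subset\mathring Q\cap\{|x|<9\}$, which is a finite union of points and smooth $(q-1)$-spheres. It has codimension at least $2$, so almost every geodesic misses it. Let $d$ be the distance of $(Q,h)$. We will always have $h\geq\frac34dx^2$.

\begin{definition}\label{step}
An \emph{$\eta$-step} replaces a configuration by another one with $R-\eta<R'\leq R$, $Q'\subset Q$ and $P\subset\mathring Q'$, such that:
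\begin{itemize}
\item $h'\geq(1-\eta)h$ on $Q'$, and $h'\leq(1+\eta)h$ along $P$;
\item every point of $Q\cap\{|x|\leq3\}$ is within Euclidean distance $\eta$ of $Q'$;
\item $d'(x,x')\leq d(x,x')+\eta$ if $x,x'\in Q'$, $|x|\leq2$ and $d(x,x')\leq5$.
\end{itemize}
\end{definition}

For any given $\eta$, a small perturbation as in Lemma \ref{general} is an $\eta$-step. So is the insertion of a thin string along a geodesic which misses $P$. Indeed, the first condition holds because $f\leq1$, and the second is clear. For the third, take a fine finite net in $\mathring Q\setminus\Gamma$, and almost minimizing paths between its points which avoid $\Gamma$. Their lengths converge as $\e\to0$. The net remains fine for $d'$, because the sets $\{|s-s_0|\leq c,\ \e\leq r\leq c\}$ have $d'$-diameter $O(c)$.

\begin{proposition}\label{reach}
Let $O\subset\mathring Q\cap\{|x|<9\}$ be open and non-empty. After finitely many steps, there is an embedded free geodesic which meets $O$ and misses $P$. The value of $\eta$ can be prescribed arbitrarily before each step.
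\end{proposition}
\begin{proof}
In the current configuration, let $O_0=O\cap\mathring Q$. Let $O_{m+1}$ be the set of initial points of geodesic segments in $\{|x|<R\}$ which end in $O_m$ and contain no point conjugate to the initial one. These sets are open, and by connectedness they cover $\mathring Q\cap\{|x|<R\}$.

For unit vectors $v,w$ at one point, making an angle $\varphi$ with $0<2^k\varphi<\pi$, let $u_k(v,w)$ be obtained by rotating $v$ towards $w$ through the angle $2^k\varphi$. Consider the statement
\begin{itemize}
\item[$(m,k)$] There are free vectors $v,w$ at a point $p$ such that the forward geodesic of $u_k(v,w)$ reaches $O_m$ inside $\{|x|<R\}$.
\end{itemize}
This is an open condition on $(p,v,w)$ and on the metric. The statement $(m,0)$ says that a free geodesic meets $O_m$. By Lemma \ref{recurrence}, it holds for some $m$.

If $m\geq1$, then $(m,0)$ implies $(m-1,k)$ for some $k$. Indeed, take a free vector $v$ at a point of $O_m$, and a direction $u\neq\pm v$ leading to $O_{m-1}$. For large $k$, the vector $w$ with $u_k(v,w)=u$ is close to $v$, so it is free.

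We now show that $(m,k)$ implies $(m,k-1)$ after finitely many steps, if $k\geq1$. Let $\Gamma$ be the geodesic of $w$, and let $c$ be the backward geodesic of $v$. Let $\sigma$ be the geodesic of $u_k(v,w)$ up to a point $z\in O_m$, taken shorter than its period if it is closed. After perturbing $(p,v,w)$, the geodesic $\Gamma$ misses $P$ and shares no segment with $c$ or $\sigma$. We stop $\Gamma$ and $c$ at a radius slightly less than $R$, and apply Lemma \ref{general} finitely many times. A small perturbation does not increase the number of double points. So, after decreasing $R$ slightly, $\Gamma$ is embedded and leaves the ball transversally, and $c$ and $\sigma$ meet $\Gamma$ only at their initial point.

Choose a broken geodesic from $z$ to $O$ as in the definition of $O_m$. Since $z\notin\Gamma$ and there are no conjugate points, a generic choice misses $\Gamma$.

Write $v=\cos\varphi\,w-\sin\varphi\,\nu$ and $v^+=\cos\varphi\,w+\sin\varphi\,\nu$, so that $u_{k-1}(v,v^+)=u_k(v,w)$. For small $t>0$, let $p_1=\exp_p(tv^+)$, and let $v_1,w_1$ be the parallel transports of $v,v^+$ to $p_1$. We claim that the backward geodesic of $v_1$, and the forward geodesic of $u_{k-1}(v_1,w_1)$ up to a point near $z$, both miss $\Gamma$. Away from $p$ this follows by continuity from $c$ and $\sigma$. Near $p$ we use normal coordinates, in which $\Gamma$ is the line $\R w$. The vectors $v^+$, $-v$ and $u_k(v,w)$ all have positive $\nu$-component, so both geodesics stay in the half-space $\{\la\cdot,\nu\ra>0\}$ there. This proves the claim.

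Fix such a $t$ and insert a thin string along $\Gamma$. For all triples in a neighborhood of $(p_1,v_1,w_1)$ independent of $\e$, the first vector is still incoming, and the geodesic of $u_{k-1}$ still reaches $O_m$. By Lemma \ref{reflection}, some geodesic comes in close to $c$ and passes close to $(p_1,w_1)$. So both vectors are incoming on a non-empty open subset of this neighborhood. By Lemma \ref{recurrence}, both are free for some triple in it. This is $(m,k-1)$.

By induction we reach $(0,0)$. A generic choice of the free geodesic, followed by Lemma \ref{general}, finishes the proof.
\end{proof}

\section{The limit space}\label{s8}
\begin{proof}[Proof of Theorem \ref{main}]
We start from the flat configuration with $R=10$ and $P=\{0\}$, and fix a small $\eta_0>0$. We proceed in rounds. Round $l\geq1$ consists of finitely many steps, whose values of $\eta$ have sum less than $2^{-l}\eta_0$.

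At the start of round $l$, choose finitely many small open sets $O\subset\mathring Q\cap\{|x|<3\}$, such that the $d$-ball of radius $1/l$ around any point of $Q\cap\{|x|\leq2\}$ contains one of them. Add a point of each to $P$, so that they remain non-empty. Then treat these sets in turn, as follows. By Proposition \ref{reach}, find an embedded free geodesic $\Gamma$ through $O$, and decrease $R$ slightly so that its ends are transverse. Choose a small $q$-disc in $O\cap\mathring Q$ which meets $\Gamma$ once, transversally, and add its boundary sphere to $P$. Finally insert a thin string along $\Gamma$.

Let $\Sigma_1,\Sigma_2,\dots$ be all the spheres so obtained, and let $\gamma_1,\gamma_2,\dots$ be the central curves of the corresponding strings. Their ends lie outside $\{|x|\leq9\}$, so the linking number with $\gamma_i$ is defined for $(q-1)$-cycles in $\{|x|<9\}\setminus\gamma_i$. The disc bounded by $\Sigma_j$ misses all earlier strings. Hence
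\begin{align}\label{linking}
\operatorname{lk}(\Sigma_j,\gamma_j)=\pm1,\qquad\operatorname{lk}(\Sigma_j,\gamma_i)=0\quad\text{for }i<j.
\end{align}

Let $(Q_l,h_l,d_l)$ be the result of round $l$. By Definition \ref{step}, $h_l\geq(1-\eta_0)dx^2$. Let $(M_l,g_l)$ be given by Proposition \ref{screw} with $\eta=2^{-l}\eta_0$, and let $p_l$ lie over $0$. The ball $B_5(p_l)$ lies over $\{|x|\leq6\}$, so it has compact closure. By the Bishop-Gromov inequality, a subsequence of the closed unit balls converges to a compact metric space $X$. This is also the limit of the closed unit balls of $(Q_l,d_l)$ around $0$. By Definition \ref{step}, $X$ is within $C\eta_0$ of the unit ball of $\R^{q+1}$. This gives the first property.

The inclusions $Q_l\to\R^{q+1}$ are uniformly Lipschitz. After passing to a subsequence, they converge to a continuous map
\begin{align*}
\Phi:X\to\{|x|\leq2\}\setminus\bigcup_i\gamma_i.
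\end{align*}
Let $U\subset X$ be open and non-empty. Choose $x\in U$ at distance less than $1$ from the base point, and points $x_l\in Q_l$ converging to $x$. Fix a large $l_0$. For every $l\geq l_0$, some sphere of round $l_0$ lies in the $d_l$-ball of radius $1/l_0+2^{1-l_0}\eta_0$ around $x_l$. Along a subsequence it is the same sphere $\Sigma_j$. Since $\Sigma_j$ is protected, the inclusions $\Sigma_j\to(Q_l,d_l)$ are uniformly Lipschitz. So they subconverge to a continuous map $\iota_j:\Sigma_j\to U$, and $\Phi\circ\iota_j$ is the inclusion of $\Sigma_j$ in $\R^{q+1}$.

This applies to every large $l_0$, so it gives infinitely many classes in $H_{q-1}(U;\Z)$. By \eqref{linking}, their images under $\Phi$ are linearly independent. Hence they are linearly independent in $H_{q-1}(X;\Z)$. Since $q-1=n-4$, this is the second property. In particular, no non-empty open subset of $X$ is contractible, so $X$ has no manifold point.
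\end{proof}

\end{document}
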